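\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\def\A{{\mathcal A}}
\def\HH{{\mathcal H}}
\def\Z{{\mathcal Z}}
\def\J{{\mathcal J}}
\def\LL{{\mathcal L}}
\def\PP{{\mathcal P}}
\def\D{{\mathbb D}}
\def\dd{{\mathsf d}}
\def\Om{\Omega}
\def\Si{\Sigma}
\def\Vir{{\mathrm{Vir}}}

\title{\bf Conformal Nets on Riemann Surfaces:\\
Segal's Axioms without Rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We associate with every local conformal net $\A$ on the circle a unitary Euclidean conformal field theory on Riemann surfaces of arbitrary genus. No rationality or finiteness condition is assumed. Each cobordism whose components have both incoming and outgoing boundary is represented by a non-zero bounded operator, and these operators satisfy Segal's axioms with the central charge of $\A$. The state space is $L^2(M,\tau)$, where $M$ is generated by a canonical representation of $\A$ and $\tau$ is a Plancherel trace.

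The restriction on the boundary cannot be dropped in general, because the spectrum may be continuous. It can be dropped if $\A$ is completely rational.

For the Virasoro net we obtain, for every $c>1$, a theory with the spectrum of Liouville theory, whose density of primary states has the growth expected from black hole entropy. For every net, the noncommutative area of Kawahigashi and Longo is proportional to the Casimir energy of the Euclidean theory.
\end{abstract}

\section{Introduction}

The subject of this paper is chiral conformal field theory in its operator algebraic form. The motivation comes from the proposal of Kawahigashi and Longo \cite{KL} to regard a local conformal net $\A$ as a noncommutative surface, whose area and Euler characteristic are read off from the expansion
\begin{equation}\label{exp}
\log\Tr(e^{-2\pi tL_0})\sim a_0/t+a_1+\cdots,\qquad t\to0^+ ,
\end{equation}
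and to compare $a_0$ with black hole entropy. They computed the coefficients for modular nets. Such nets have finitely many sectors, and their characters are assumed to transform like the amplitudes of a Euclidean theory on a torus. However, the net that occurs most often in black hole physics, the Virasoro net with large central charge, has a continuum of sectors. One would like to know whether there is a Euclidean theory on surfaces behind an \emph{arbitrary} net. We show that there is one, in every genus.

The content of the paper is the following.
\begin{itemize}
\item In Sect.~\ref{segal} we recall Segal's axioms and earlier work, and we state the main result, Theorem \ref{main}. It assigns to a cobordism $W$ from $m$ circles to $n$ circles, each component of which meets both sides, a bounded operator
\[
\Z(W):\HH^{\otimes m}\to\HH^{\otimes n},\qquad \Z(W_2W_1)=\Z(W_2)\Z(W_1).
\]

\item We start from the genus zero vacuum amplitudes of Henriques and Tener \cite{HT2}. In Sects.~\ref{planar} and \ref{open} we sew them into a partition function $Z(\Si)$ for every surface with boundary. Only the vacuum sector enters. Positivity in the natural cone of a multi-interval algebra gives the basic estimate
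\[
0<Z(\Si\cup W)\le \Lambda\,Z(\Si),
\]
where $\Lambda$ depends on $W$ and on a collar of $\Si$, but not on the rest of $\Si$.

\item In Sect.~\ref{closed} we prove that $Z$ is reflection positive across closed curves. The reason is that a rectangle defines an element of the Haagerup space $L^4$ of a two-interval algebra. An annulus is made of two rectangles, so it defines an element of $L^2$. This produces $\HH$, and the basic estimate shows that every $\Z(W)$ is bounded. We never decompose into sectors, which is why no finiteness condition is needed.

\item In Sect.~\ref{ham} we identify $\HH$ with $L^2(M,\tau)$, and the Hamiltonian with $L_0+\bar L_0-c/12$.

\item In Sect.~\ref{inv} we return to \eqref{exp} and treat the Virasoro nets and the completely rational nets. The invariants of \cite{KL} become amplitudes:
\[
\text{\footnotesize\begin{tabular}{|c|l|l|l|}
{\it Invariant}&{\it Surface}&{\it Value}&{\it Nets}\\ \hline
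$a_0$ & cylinder $A_1$ of length $1$ & $\pi\log\|\Z(A_1)\|$ & all\\
$a_1$ & unit sphere & $-\log\Z(S^2)$ & completely rational\\ \hline
\end{tabular}}
\]

\item The results quoted from the literature, and some lemmas derived from them, are collected in the appendices. Appendix \ref{nets} also fixes the notation.
\end{itemize}

\section{On Segal's axioms}\label{segal}

\noindent{\it Cobordisms and the conformal anomaly} \cite{Se,Ga}. A \emph{cobordism} $W:m\to n$ is a compact Riemann surface with $m$ incoming and $n$ outgoing boundary circles, each with a real analytic parametrization $\gamma$ by $S^1$. The parametrization preserves the boundary orientation on outgoing circles and reverses it on incoming ones. Replacing $\gamma(z)$ by $\gamma(\bar z)$ \emph{turns} a circle from one kind into the other. The complex conjugate surface with the same parametrizations is $W^*:n\to m$. We call $W$ \emph{two-sided} if each component has an incoming and an outgoing circle.

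All surfaces carry a smooth conformal metric $g$, often omitted from the notation. With $\mathsf K$ and $\mathsf k$ the Gaussian and geodesic curvature, the Liouville action is
\[
\LL(\sigma,g)\equiv\frac1{24\pi}\Big(\int_W(|\nabla\sigma|^2+2\mathsf K\sigma)\,{\rm d}v_g+2\int_{\partial W}\mathsf k\,\sigma\,{\rm d}\ell_g\Big).
\]
It is additive under cutting along smooth curves, and $\LL(\sigma+\sigma',g)=\LL(\sigma,g)+\LL(\sigma',e^{2\sigma}g)$.

\smallskip\noindent{\it Known models}. To our knowledge, unitary theories with bounded amplitudes in all genera have been constructed only for particular models. The main examples are free theories, see \cite{Se,Te}, and Liouville theory with $c>25$, which was obtained by probabilistic methods in \cite{GKRV}. For rational theories there are algebraic solutions of the sewing constraints \cite{FRS,HK}, and spaces of conformal blocks have been defined for completely rational nets \cite{BDH}. For an algebraic approach to conformal blocks beyond the rational case see \cite{MW}.

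\smallskip\noindent{\it From nets to surfaces}. Henriques proposed to construct Segal's functor from a net in \cite{He1}. The closest earlier result is the theorem of Henriques and Tener \cite{HT2}, who construct the genus zero amplitudes in the vacuum sector of any net and prove the trace class condition. It is our main input (Theorem \ref{HT}). They also announce further work on full theories. A Minkowskian open/closed theory, possibly without a vacuum, has been associated with a net by Gui \cite{Gu}.

\smallskip\noindent{\it Open and closed channels}. The comparison of the two channels of an annulus goes back to Cardy \cite{Ca}. Costello \cite{Co} showed, in the topological setting, that an open theory generates a closed one with a restriction on the boundary. We use the reconstruction and the multiple reflection method of Osterwalder and Schrader \cite{OS}. The relation between fourth roots of modular operators and $e^{-sL_0}$ is due to Buchholz, D'Antoni and Longo \cite{BDL}, and Xu \cite{Xu} has used it for two-interval states in a form close to our formula \eqref{quarter}.

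\smallskip
We can now state our result. For an operator $L_0$ affiliated with $M$, we write $L_0$ and $\bar L_0$ for its left and right action on $L^2(M,\tau)$.

\begin{theorem}\label{main}
Let $\A$ be a local conformal net with central charge $c$. There are a Hilbert space $\HH$ and, for each isomorphism class of two-sided cobordisms $W:m\to n$ with metric $g$, a non-zero bounded operator $\Z(W,g):\HH^{\otimes m}\to\HH^{\otimes n}$, with the following properties.
\begin{itemize}
\item[$(a)$] Sewing outgoing circles of one cobordism to incoming circles of another corresponds to composition, disjoint union to tensor product, and relabelling of circles to permutation of factors. Moreover $\Z(W^*)=\Z(W)^*$.

\item[$(b)$] $\Z(W,e^{2\sigma}g)=e^{c\LL(\sigma,g)}\Z(W,g)$.

\item[$(c)$] There is an antiunitary involution $\Theta$ of $\HH$ such that
\[
\langle\Z(W)(\xi\otimes\eta),\zeta\rangle=\langle\Z(W')\xi,\zeta\otimes\Theta\eta\rangle
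\]
whenever $W'$ is two-sided and is obtained by turning the last incoming circle of $W$.

Let $W$ be connected with $m,n\ge2$, and let $\check W$ be obtained by sewing its last outgoing circle to its last incoming one. For $\xi,\zeta$ in dense subspaces, the operator $(\zeta^*\otimes1)\Z(W)(\xi\otimes1)$ on $\HH$ is of trace class, with trace $\langle\Z(\check W)\xi,\zeta\rangle$.

\item[$(d)$] $\HH=L^2(M,\tau)$, where $M$ is the von Neumann algebra generated by a representation $\pi$ of $\A$ and $\tau$ is a normal faithful semifinite trace. The flat cylinder $A_t$ of circumference $2\pi$ and length $t$ has amplitude
\[
\Z(A_t)=e^{-t(L_0+\bar L_0-c/12)} ,
\]
where $L_0$ is the conformal Hamiltonian of $\pi$. Replacing an outgoing parametrization $\gamma$ by $\gamma\circ\phi^{-1}$ acts by $\xi\mapsto U_\pi(\phi)\xi U_\pi(\phi)^*$.

\item[$(e)$] There is a total family of boundary states $[X]$ in each $\HH^{\otimes n}$ such that
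\[
\langle[X_1],[X_2]\rangle=Z(X_2^*X_1),\qquad \Z(W)[X]=[WX],
\]
where $Z$ is the vacuum correlation function of $\A$ defined in Sect.~\ref{open}.
\end{itemize}
\end{theorem}

The boundary states are defined in Sect.~\ref{closed}. Property $(e)$ determines the theory up to unitary equivalence.

\section{Planar amplitudes and the conformal anomaly}\label{planar}

We use the notation of Appendix \ref{nets}. Thus $H$ is the vacuum Hilbert space, with the bilinear form $(\xi,\eta)=\langle\xi,J\eta\rangle$. A multidisc $B$ has a Hilbert space $H(B)$, inclusions give maps $Y$, and $\langle O\rangle_C$ is the correlator of $O\in H(B)$ on a sphere $C\supset B$.

For a sphere or a disc $D$, define $\dd(D,g)>0$ by the rule
\[
\dd(D,e^{2\sigma}g)=e^{c\LL(\sigma,g)}\dd(D,g)
\]
and the value $1$ on the unit sphere and the unit hemisphere. This is well defined because the M\"obius groups have no non-trivial characters. If $g$ is a metric on the unit disc $\D$ that equals $|{\rm d}z/z|^2$ for $e^{-t}\le|z|\le1$, comparison with the flat metric gives
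\begin{equation}\label{cyl}
\dd(\D,g)/\dd(e^{-t}\D,g)=e^{ct/6}e^{-ct/12}=e^{ct/12}.
\end{equation}

Let $P$ be a connected surface of genus zero with $n\geq0$ outgoing circles. In this section their parametrizations $\gamma_j$ need only be smooth. Weld a copy $D_j$ of $\D$ to each circle by $\gamma_j(z)\sim\bar z$, and extend $g$ to the resulting sphere $C$. For a multidisc $B$ in the interior of $P$ and $O\in H(B)$, define $\Phi_P(O)\in H^{\otimes n}$ by
\begin{equation}\label{Phi}
(\Phi_P(O),\eta_1\otimes\dots\otimes\eta_n)\equiv
\Big(\frac{\dd(C)}{\prod_j\dd(D_j)}\Big)^{1/2}\langle O\otimes\eta_1\otimes\dots\otimes\eta_n\rangle_C .
\end{equation}
This does not depend on the extension of $g$, and it is multiplied by $e^{c\LL(\sigma,g)/2}$ under a change of metric. It is unchanged if $B$ is enlarged and $O$ is replaced by $YO$. Also $J^{\otimes n}\Phi_P(O)=\Phi_{\bar P}(\bar O)$, where $\bar P$ has the parametrizations $\gamma_j(\bar z)$.

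\begin{lemma}\label{sew}
$(i)$ $\Phi_P$ is a bounded map from $H(B)$ to the projective tensor power of $H$.

$(ii)$ Let $P'\equiv P\cup D_2\cup\dots\cup D_n$, and let $\iota:H(P')\to H$ be the unitary implementing $\gamma_1^{-1}$ with $\langle\iota\Om_{P'},\Om\rangle>0$. The contraction of $\Phi_P(O)$ with $\eta_2\otimes\dots\otimes\eta_n$ is
\begin{equation}\label{op}
\Big(\frac{\dd(P')}{\prod_{j\ge2}\dd(D_j)}\Big)^{1/2}\iota\,Y(O\otimes\eta_2\otimes\dots\otimes\eta_n).
\end{equation}
This formula defines a bounded map $\Phi_P:H(B)\to H^{\otimes n}$ also when $B$ touches the first circle. Inserting $x\in\A(K)$ along $\gamma_1(K)$ multiplies $\Phi_P(O)$ by $x\otimes1$.

$(iii)$ Let $P$ be obtained by sewing two distinct surfaces $P_1,P_2$ along one circle of each, by $\gamma(z)\sim\gamma'(\bar z)$. The contraction of $\Phi_{P_1}(O_1)$ with $\Phi_{P_2}(O_2)$ is $\lambda\Phi_P(O_1\otimes O_2)$, with a phase $\lambda$ independent of $O_1,O_2$. Here $O_1$ may touch the sewing circle. If the sphere $C$ has a reflection that preserves both sides of this circle and acts on it by $z\mapsto\bar z$, then $\lambda=1$.
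\end{lemma}

\begin{proof}
$(i)$ Enlarge each $D_j$ slightly. The functional \eqref{Phi} factors through the tensor product of the corresponding maps $Y$, and each of them is of trace class by Theorem \ref{HT}.

$(ii)$ Apply Lemmas \ref{split} and \ref{overlap} to $C=P'\cup D_1$, with the pairing $b(\xi,\eta)=(\iota\xi,\eta)$. If $B$ touches the first circle, enlarging $D_2,\dots,D_n$ shows that \eqref{op} is a Hilbert--Schmidt operator in the $\eta$'s, with norm at most a constant times $\|O\|$. The last claim is the intertwining property of $Y$.

$(iii)$ Use \eqref{op} on both sides of the sewing circle, and apply the same two lemmas to $C=P_1'\cup P_2'$ with $b(\xi,\eta)=(\iota_1\xi,\iota_2\eta)$. This gives the formula, and $\lambda$ is the phase of $(\iota_1\Om,\iota_2\Om)$.

Let $u(\phi)\equiv U(\phi)\Om$, with the phase fixed by $\langle u(\phi),\Om\rangle>0$. In the symmetric case $\iota_k\Om=u(\phi_k)$, where $\phi_k$ fixes $\pm1$ and commutes with complex conjugation. Then $Ju(\phi_k)=u(\phi_k)$, so $(u(\phi_1),u(\phi_2))$ is real. It never vanishes by Lemma \ref{overlap}, and such diffeomorphisms form a connected set. Hence it is positive.
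\end{proof}

Turning circles, we also regard $\Phi_P(O)$ as an operator. By \eqref{cyl} and \eqref{op}, the flat cylinder has $\Phi_{A_t}=e^{-t(L_0-c/24)}$.

\section{The partition function of a bordered surface}\label{open}

\subsection{Sewing along arcs}

A \emph{bordered surface} is a compact Riemann surface $\Si$ all of whose components have non-empty boundary. Let $\hat\Si$ be its double. We write $\theta$ for the reflection of $\hat\Si$ and for the induced antiunitaries $H(B)\to H(\theta B)$.

An \emph{arc} is a properly embedded interval in $\Si$ whose double is a smooth circle. We parametrize this circle so that $\theta$ acts by $z\mapsto\bar z$. A \emph{half-disc} is a simply connected region cut off by one arc. An \emph{insertion} is a vector $O\in H(B)$, where $B\subset\hat\Si$ is a multidisc contained in the double of a disjoint union of half-discs. Any disjoint family of interior discs and half-discs of $\Si$ can be enlarged to a disjoint family of half-discs.

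A finite system of disjoint arcs \emph{fills} $\Si$ if it cuts $\Si$ into simply connected polygons $P_j$. The double $\hat P_j$ of a polygon along $\partial\Si$ has genus zero. Suppose that $g$ has a smooth double, choose a filling system whose double avoids $B$, and put
\[
Z(\Si,g;O)\equiv\text{the contraction of }\Big(\bigotimes_j\Phi_{\hat P_j}\Big)(O)\text{ along all doubled arcs}.
\]
By Lemma \ref{sew}$(i)$ the contractions converge absolutely, and $Z$ is bounded in $O$. We omit $O$ when it is empty or understood.

\begin{proposition}\label{indep}
$Z(\Si,g;O)$ does not depend on the filling system or on its parametrization.
\end{proposition}

\begin{proof}
An additional arc divides one polygon into two, so it does not change $Z$ by Lemma \ref{sew}$(iii)$. Two disjoint filling systems therefore give the same value. Using parallel copies, we may thus change parametrizations and assume that two given systems $\alpha,\beta$ are transversal, with distinct endpoints.

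We reduce the number of intersections by the usual surgery \cite{Ha}. Follow an arc of $\beta$ from an endpoint to its first intersection $p$ with $\alpha$, say with $a\in\alpha$. Let $a',a''$ be the two arcs that run parallel to this segment and then parallel to one half of $a$. They are disjoint from $\alpha$ and avoid the insertion, so we add them to $\alpha$. Now $a,a',a''$ bound a hexagon, which differs from the polygon on the other side of $a$. Hence we may delete $a$. This removes the intersection $p$ and creates no new one.
\end{proof}

From the properties of $\Phi$ we obtain
\begin{equation}\label{weyl}
\begin{gathered}
Z(\Si,e^{2\sigma}g;O)=e^{c\LL(\sigma,g)}Z(\Si,g;O),\qquad Z(\Si;YO)=Z(\Si;O),\\
Z(\bar\Si;\bar O)=Z(\Si;\theta O)=\overline{Z(\Si;O)} .
\end{gathered}
\end{equation}
We use the first formula to define $Z$ for all metrics.

\begin{lemma}\label{cut}
Let $k$ disjoint arcs, avoiding the insertions, separate $\Si$ into two parts $F$ and $G$. Let $G^\circ$ be $G$ with a half of $\D$ attached along each arc. Then
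\[
Z(\Si;O_G\otimes O_F)=Z(G^\circ;O_G\otimes\Psi),
\]
where $\Psi\in H^{\otimes k}$ is inserted in the doubles of the new half-discs. The vector $\Psi$ depends only on $F$, $O_F$, and the metrics on $F$ and on these half-discs.
\end{lemma}

\begin{proof}
Complete the arcs to a filling system. By \eqref{Phi} we can take for $\Psi$ the contraction of the amplitudes of the polygons in $F$, multiplied by $\prod_j\dd(D_j)^{-1/2}$.
\end{proof}

The next lemma is a Euclidean form of the Reeh--Schlieder property.

\begin{lemma}\label{RS}
Let $\Si$ be connected. Suppose that bounded linear maps $f_B$ from $H(B)$ to a Banach space are given for all multidiscs $B$ as above, and that they are compatible with the maps $Y$. Then, for any disc $B_0$ in the interior of $\Si$, the closure of the range of $f_{B_0}$ contains the range of every $f_B$.
\end{lemma}

\begin{proof}
If $B\subset B'$ and each component of $B'$ meets $B$, then $Y$ has dense range, so $f_B$ and $f_{B'}$ have the same closed range. Enlarge $B$ to the double of a union of half-discs, shrink this to a union of interior discs of $\Si$, and enlarge again to a single interior disc. Any two interior discs are joined by a chain of inclusions.
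\end{proof}

\subsection{Positivity and growth}

Let $\PP_k\subset H^{\otimes k}$ be the natural cone of $\A(S^+)^{\otimes k}$ with respect to the vacuum. It is also the natural cone of $\A(S^-)^{\otimes k}$. It is self-dual, and its vectors are fixed by $J^{\otimes k}$, which we abbreviate to $J$. An insertion is \emph{positive} if it has the form $a\otimes\theta a$, where $a$ is a product vector in a multidisc in the interior of $\Si$.

\begin{lemma}\label{cone}
Let $F$ be a disjoint union of polygons bounded by $k$ arcs. Suppose that, in the outgoing parametrizations of $\hat F$, these arcs all correspond to $S^+$, or all to $S^-$.

$(i)$ If $O$ is positive, then $\Phi_{\hat F}(O)\in\PP_k$.

$(ii)$ Let $F'\supset F$ be a polygon bounded by the same arcs and equal to $F$ near them. Let $O$ be a positive insertion in $F'\smallsetminus F$. Then $\Lambda\Phi_{\hat F}-\Phi_{\hat F'}(O)\in\PP_k$ for some $\Lambda>0$.
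\end{lemma}

\begin{proof}
Say the arcs correspond to $S^+$. Attaching lower halves of $\D$ to $F$ gives a multidisc $F^\circ$, whose double is the union of the spheres in \eqref{Phi}. Let $K$ be a compact interval in the open semicircle $S^-$, and let $x$ lie in the algebraic tensor power $\A(K)^{\odot k}$. The vectors $xJx\Om$ are dense in $\PP_k$ by Kaplansky's theorem. Such a vector is obtained by inserting $x$ along the copies of $K$, and its mirror image along their reflections. Lemma \ref{split}, applied to the double of $F^\circ$, gives
\[
(\Phi_{\hat F}(a\otimes\theta a),xJx\Om)=w_F\,\|Y(a\otimes x\Om)\|^2_{H(F^\circ)},
\]
where $w_F>0$ is the prefactor in \eqref{Phi}. So $(i)$ follows by self-duality.

For $(ii)$, the vector $Y(a\otimes x\Om)\in H(F'^\circ)$ is the image of $Y(x\Om)\in H(F^\circ)$ under the map $Y(a\otimes\cdot\,)$. This map is bounded, because Theorem \ref{HT} allows the boundaries of $F^\circ$ and $F'^\circ$ to touch. Self-duality again gives the claim.
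\end{proof}

\begin{proposition}\label{growth}
If $O$ is positive, then $Z(\Si;O)\ge0$.

Let $W$ be a two-sided cobordism with a positive insertion $O'$, and let $\varepsilon>0$. There is $\Lambda$ with the following property. Let $\Si$ be a bordered surface with a positive insertion $O$. Sew the incoming circles of $W$ to boundary circles of $\Si$ that have flat collars $A_\varepsilon$ free of insertions. Then
\[
Z(\Si\cup W;O\otimes O')\le\Lambda\,Z(\Si;O).
\]
\end{proposition}

\begin{proof}
Take a filling system and replace each arc by two parallel ones. Colour the thin strips black and the other polygons white. Parametrize the arcs by $S^+$ as seen from the black side, and so by $S^-$ from the white side. By Lemma \ref{cone}$(i)$, $Z(\Si;O)$ is the scalar product of two vectors in a natural cone, so it is non-negative.

Since $W$ is two-sided, $\Si\cup W$ is obtained from $\Si$ by attaching $1$-handles and then collars. A collar $S^1\times[0,1]$ can be attached in two steps: first the region under the graph of a bump function that equals $1$ on an interval, then the rest. We get surfaces with smooth boundary
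\[
\Si=\Si_0\subset\Si_1\subset\dots\subset\Si_r=\Si\cup W ,
\]
each obtained from the preceding one by attaching a topological disc along one or two intervals. We arrange that each disc carrying $O'$ lies inside one of the attached pieces.

Consider one step. Let $F\subset\Si_j$ consist of one or two thin half-discs, free of insertions, that contain neighbourhoods of the attaching intervals. Let $F'$ be the union of $F$ and the attached piece. Fill the common complement with arcs and colour it as above, counting $F$ and $F'$ as black. Then, with the insertions understood,
\[
Z(\Si_j)=(\Psi_{\rm w},\Psi_{\rm b}\otimes\Phi_{\hat F}),\qquad
Z(\Si_{j+1})=(\Psi_{\rm w},\Psi_{\rm b}\otimes\Phi_{\hat F'}),
\]
where $\Psi_{\rm w}$ and $\Psi_{\rm b}$ lie in natural cones and are the same in both formulas. Lemma \ref{cone}$(ii)$ gives $Z(\Si_{j+1})\le\Lambda_jZ(\Si_j)$.

Here the metrics have to be modified so as to have smooth doubles. Near the untouched boundary of $\Si$ this multiplies both sides by the same factor. All other modifications, and all choices of $F$ and $F'$, take place in $W$ and the collars. So the constants do not depend on $\Si$ or $O$.
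\end{proof}

\begin{corollary}\label{strict}
$Z(\Si)>0$ for every bordered surface $\Si$.
\end{corollary}

\begin{proof}
Let $P$ be a polygon bounded by $k$ arcs. An insertion along a short interval of $\partial\hat P$ is a limit of interior insertions, since $Y$ has dense range. By Lemma \ref{sew}$(ii)$, the closed span of the vectors $\Phi_{\hat P}(O)$ is therefore invariant under the local algebras of each tensor factor. It is non-zero, so it is $H^{\otimes k}$. Using a black and white filling, we see that $Z(\Si';\cdot\,)$ does not vanish identically on any bordered surface $\Si'$.

Let $\Si$ be connected and let $\Si'$ be $\Si$ with a collar added. By Lemma \ref{RS} and polarization, $Z(\Si';O')\ne0$ for some positive $O'$ in this collar. Now apply Prop.~\ref{growth}.
\end{proof}

\section{Reflection positivity and the closed sector}\label{closed}

An \emph{end} $X$ with $n$ circles is a compact Riemann surface with $n$ analytically parametrized outgoing circles and some unparametrized, or \emph{free}, boundary circles, at least one in each component. It carries an insertion $O$ in its double $\hat X$ along the free boundary; half-discs are taken along the free boundary only. The conjugate surface $X^*$ carries $\bar O$. For two ends with $n$ circles, $X_2^*X_1$ is a bordered surface with an insertion.

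We first take all metrics to be \emph{standard}, namely equal to $|{\rm d}z/z|^2$ near each parametrized circle, in the coordinate that extends the parametrization.

\subsection{Rectangles and $L^4$ spaces}

An end is \emph{annular} if it is an annulus with one parametrized circle $\Gamma$. Put $N\equiv\A(S^+)\otimes\A(S^+)$, and identify $H\otimes H$ with $L^2(N)$ as in Appendix \ref{Lp}.

\begin{proposition}\label{cardy}
$(i)$ The kernel $Z(X_2^*X_1)$ on annular ends is positive semidefinite. We denote by $\HH$ the associated Hilbert space and by $[X]$, or $[X,O]$, the vector given by $X$.

$(ii)$ For each fixed annulus $X$, the vectors $[X,O]$ are total in $\HH$.

$(iii)$ There is a representation $\pi$ of $\A$ on $\HH$ such that
\begin{equation}\label{worm}
\langle\pi(x)[X_1],[X_2]\rangle=Z(X_2^*X_1;\,O_1\otimes x\otimes\bar O_2),\qquad x\in\A(K),
\end{equation}
where $x$ is inserted along $K\subset\Gamma$ from the side of $X_1$. Insertions along $\theta\Gamma$ define in the same way operators that commute with $\pi$.
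\end{proposition}

\begin{proof}
$(i)$ Fix an interval $I\subset S^1$. In each annular end $X$, join the endpoints of $I$ to the free boundary by two disjoint paths that avoid the half-discs of the insertion, are radial near $\Gamma$, and have smooth doubles. The doubled paths cut $\hat X$ into a rectangle $R^+$ with sides $I$ and $\theta I$, and a second rectangle $R^-$. By linearity and continuity we may assume $O=a^+\otimes a^-$, with $a^\pm$ in $R^\pm$.

Parametrize each doubled path by $S^+$, following the boundary orientation of $R^+$, with unit speed near its endpoints, and so that $\theta$ acts by $z\mapsto-\bar z$. For two ends, the torus $\widehat{X_2^*X_1}$ is the union of the two cylinders $R_1^\pm\cup\overline{R_2^\pm}$, whose boundary circles are now smoothly parametrized. Rotating these parametrizations by a right angle does not change a contraction and brings $\theta$ to the form $z\mapsto\bar z$. So Prop.~\ref{indep} gives
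\begin{equation}\label{TT}
Z(X_2^*X_1)=\tr(T^+_{12}T^-_{12}),\qquad
T^\pm_{12}\equiv\Phi_{R_1^\pm\cup\overline{R_2^\pm}}\big(a_1^\pm\otimes\overline{a_2^\pm}\big)\in L^2(N).
\end{equation}

Attach lower halves of $\D$ to the two cut sides of $R^+$, obtaining a disc $R^{+\circ}$. Its boundary consists of $I$, $\theta I$ and two diameters. The smooth structure of this circle and the action of $\theta$ on it do not depend on $X$, because all data are standard near the four junctions. Parametrize it once and for all so that $\theta$ is complex conjugation. The algebras of the two diameters, identified with $\A(S^+)$ as in Lemma \ref{diam}, make $H$ a left $N$-module. This module is normal by the split property. As $N$ is a type III factor, we may identify it with $L^2(N)$, again once and for all.

Extend the metric of $R^+$ to the half-discs so that, near the diameters, it equals a fixed rotation invariant standard metric on $\D$. The sphere obtained by capping $R_1^+\cup\overline{R_2^+}$ is $R_1^{+\circ}\cup\overline{R_2^{+\circ}}$. Since $\LL$ is local, the factor $(\dd(D_1)\dd(D_2))^{1/2}$ of the two caps has the form $k(X_1)k(X_2)$ with $k>0$. Put
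\[
\zeta^+\equiv k(X)^{-1}\Phi_{R^{+\circ}}(a^+)\in H\simeq L^2(N).
\]
Let $x=x_1\otimes x_2\in N$, with $x_1,x_2$ localized in compact subintervals. By Lemma \ref{diam}, placing $h^{1/4}xh^{1/4}$ in the two caps is the same as inserting $x$ along the diameters from the side of $R_1^{+\circ}$. Lemma \ref{sew}$(ii),(iii)$ now gives
\[
\tr(T_{12}^+\,h^{1/4}xh^{1/4})=\langle x\zeta_1^+,\zeta_2^+\rangle .
\]
The phase is $1$ because of the symmetry $\theta$. By normality,
\begin{equation}\label{quarter}
h^{1/4}T_{12}^+h^{1/4}=\zeta_1^+(\zeta_2^+)^* .
\end{equation}
Taking $X_1=X_2$, Lemma \ref{L4} shows that $\zeta^+=h^{1/4}\xi^+$ for a unique $\xi^+\in L^4(N)$. Since $h$ is non-singular, \eqref{quarter} becomes $T^+_{12}=\xi_1^+(\xi_2^+)^*$.

The rectangle $R^-$ receives upper halves of $\D$, so the diameters act on the right. The same argument gives $\zeta^-=\xi^-h^{1/4}$ and $T_{12}^-=(\xi_2^-)^*\xi_1^-$. Therefore
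\[
Z(X_2^*X_1)=\tr\big(\xi_1^+(\xi_2^+)^*(\xi_2^-)^*\xi_1^-\big)=\langle\xi_1^-\xi_1^+,\xi_2^-\xi_2^+\rangle .
\]
This proves $(i)$, and $[X]\mapsto\xi^-\xi^+$ is an isometry of $\HH$ into $L^2(N)$.

$(ii)$ Fix $X$, and let $\mathcal E\subset L^4(N)$ be the closed span of the elements $\xi^+(a)$, for all insertions $a$ in $R^+$. Write $\xi_0$ for the element without insertion. Its right support is $1$, since the corresponding vector $\zeta^+$ is cyclic for $N$ by the Reeh--Schlieder theorem.

Given $a$, let $B\subset R^+$ be a thin disc that touches the first cut side along a compact subinterval $K$. We have $\|\xi^+\|_4^2=\|T^+_{11}\|_2$. So by Lemma \ref{sew}$(ii)$ the map $e\mapsto\xi^+(a\otimes e)$, defined on the dense subspace of $H(B)$ coming from a small interior disc, extends to a bounded map $H(B)\to\mathcal E$. For $x\in\A(K)$ the same lemma gives
\[
\xi^+(a\otimes x\Om_B)\,\xi_0^*=(x\otimes1)\,\xi^+(a)\,\xi_0^* .
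\]
Cancelling $\xi_0^*$, we find that $\mathcal E$ is invariant under $x\otimes1$. The same holds for $1\otimes x$. Hence $\mathcal E\supset N\xi_0$, which is dense in $L^4(N)$. Likewise the elements $\xi^-$ are total in $L^4(N)$. As $L^4(N)L^4(N)=L^2(N)$, we obtain $(ii)$, and $\HH\simeq L^2(N)$.

$(iii)$ The algebras of the sides $I$ and $\theta I$ act on the module $H\simeq L^2(N)$ and commute with each other and with $N$. So an element $x$ of either algebra acts as right multiplication by some $r(x)\in N$. This defines commuting normal representations on $\HH\simeq L^2(N)$.

Let $x$ be localized in a compact subinterval of the open side. If we insert $x$ in the derivation of \eqref{quarter}, then $T^+_{12}$ is replaced by $\xi^+_1r(x)(\xi_2^+)^*$. This is \eqref{worm}. The right side of \eqref{worm} does not depend on $I$, so the representations for different intervals are compatible. Any two short intervals lie in a common $I$, so the commutation holds in general by additivity.
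\end{proof}

\subsection{Several circles}

\begin{proposition}\label{tensor}
Every end $X$ with $n$ circles determines a vector $[X]\in\HH^{\otimes n}$, such that disjoint unions give tensor products and
\[
\langle[X_1],[X_2]\rangle=Z(X_2^*X_1).
\]
\end{proposition}

\begin{proof}
Join the $n$ circles to the free boundary by disjoint paths avoiding the insertion. A thin neighbourhood $G_i$ of the $i$-th circle and its path is an annulus cut off by one arc. By Lemma \ref{cut}, in any sewn surface we may replace $X$ by $G_1^\circ\sqcup\dots\sqcup G_n^\circ$ with a fixed insertion $\Psi\in H^{\otimes n}$. The maps $\eta\mapsto[G_i^\circ,\eta]$ from $H$ to $\HH$ are bounded. Define $[X]$ as the image of $\Psi$ under their tensor product.

The formula for the scalar product holds when both vectors $\Psi$ are elementary tensors, and then in general by continuity. Products of annular ends are total, so $[X]$ does not depend on the choices.
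\end{proof}

\subsection{The amplitudes}

If $W:m\to n$ is two-sided and $X$ is an end with $m$ circles, then $WX$ is an end with $n$ circles.

\begin{proposition}\label{bounded}
There is a unique bounded operator $\Z(W)$ with $\Z(W)[X]=[WX]$ for all ends $X$.
\end{proposition}

\begin{proof}
Call an end \emph{simple} if it is a disjoint union of annular ends with positive insertions. Simple ends give a total set of vectors, by Lemma \ref{RS} and polarization. Let $v$ be a formal linear combination of simple ends and put
\[
\mu_k\equiv\langle[(W^*W)^kv],[v]\rangle .
\]
Then $\mu_1=\|[Wv]\|^2$ and $\mu_{2k}=\|[(W^*W)^kv]\|^2$, so $|\mu_k|^2\le\mu_0\mu_{2k}$.

The number $\mu_k$ is a fixed linear combination of terms $Z(X_2^*(W^*W)^kX_1)$ with $X_1,X_2$ simple. Regard all circles of $X_1$ as free, and apply Prop.~\ref{growth} to attach the copies of $W^*W$ one at a time, and finally $X_2^*$. All steps but the first and the last have the same constant $\Lambda$, which depends only on $W$. Thus $|\mu_k|\le\Lambda_v\Lambda^k$, and
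\[
\mu_1\le\mu_0^{1-2^{-j}}\big(\Lambda_v\Lambda^{2^j}\big)^{2^{-j}}\longrightarrow\Lambda\mu_0,\qquad j\to\infty .
\]
So $[v]\mapsto[Wv]$ is well defined and extends to a bounded operator $\Z(W)$. Pairing simple ends shows that $\Z(W)^*=\Z(W^*)$. For an arbitrary end $X_1$ and a simple end $X_2$,
\[
\langle\Z(W)[X_1],[X_2]\rangle=\langle[X_1],[W^*X_2]\rangle=Z(X_2^*WX_1)=\langle[WX_1],[X_2]\rangle .\qedhere
\]
\end{proof}

We extend $[X]$ and $\Z(W)$ to arbitrary metrics by the factor $e^{c\LL(\sigma,g)}$. This is consistent by \eqref{weyl}. Since $\LL$ is additive, Props.~\ref{tensor} and \ref{bounded} remain true whenever the metrics are restrictions of a metric on the sewn surface.

\begin{proof}[Proof of Theorem \ref{main}, except $(d)$]
We have proved $(b)$ and $(e)$, and $\Z(W)\neq0$ by Cor.~\ref{strict}.

If $W$ is sewn to only some circles of an end $X$, the resulting vector is $(\Z(W)\otimes1)[X]$. This is clear for unions of annular ends, and follows in general by continuity in the vector $\Psi$ of Prop.~\ref{tensor}. Now $(a)$ follows by evaluating on ends.

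Let $\Theta[X]$ be the vector of $X^*$ with its circle turned. By \eqref{weyl} this defines an antiunitary involution. On products of annular ends, the two sides of the first formula in $(c)$ are values of $Z$ on the same surface.

For the second part of $(c)$, let $X$ be a connected surface with free boundary, one incoming circle and one outgoing circle. Turning the incoming circle gives a vector in $\HH\otimes\HH$. Through $\Theta$ this is a Hilbert--Schmidt operator $k_X$ with $k_X[X']=[XX']$. By Prop.~\ref{tensor}, $\Tr(k_{X_2}k_{X_1})$ is the value of $Z$ on the surface obtained by sewing $X_1$ and $X_2$ along both circles.

Now let $\xi,\zeta$ be products of annular ends. The operator in $(c)$ is then $k_X$, for a surface $X$ with at least two free circles. Cut $X$ along an analytic circle as $X_2X_1$, so that both parts have free boundary. Then $k_X=k_{X_2}k_{X_1}$ is of trace class and has the stated trace.
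\end{proof}

\section{The Plancherel trace and the Hamiltonian}\label{ham}

Here we prove Theorem \ref{main}$(d)$. Let $M$ be the von Neumann algebra generated by $\pi$, and let $L_0$ be the conformal Hamiltonian of $\pi$, which is affiliated with $M$. By \eqref{weyl}, the formula $\J[X,O]\equiv[X,\theta O]$ defines an antiunitary involution. It exchanges insertions along $\Gamma$ and $\theta\Gamma$, so $\J M\J\subset M'$.

Let $X_s$ be the flat annular end of length $s$, and put $\Xi_s\equiv[X_s]$ and $\Z_t\equiv\Z(A_t)$. The operator $\Z_t=\Z_{t/2}^*\Z_{t/2}$ is positive and commutes with $\J$, and $\Z_t\Xi_s=\Xi_{s+t}$. It has dense range by Prop.~\ref{cardy}$(ii)$ and Lemma \ref{RS}, so it is non-singular.

For $x\in\A(K)$, with $K$ a short interval, define the modes
\[
x_n\equiv\frac1{2\pi}\int_0^{2\pi}e^{-in\vartheta}e^{i\vartheta L_0}\pi(x)e^{-i\vartheta L_0}\,{\rm d}\vartheta .
\]
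They generate a graded $*$-algebra $M_0$, which is weakly dense in $M$. Realize $A_t$ as $\{e^{-t}\le|z|\le1\}$ and $\hat X_s$ as $A_{2s}$. Let $x(q)$ be the insertion obtained by transporting $x$ by $z\mapsto qz$.

\begin{lemma}\label{modes}
We have $\Z_tx_n=e^{-nt}x_n\Z_t$, and
\[
[X_s,x(q)]=\sum_nq^nx_n\Xi_s,\qquad e^{-2s}<|q|<1 .
\]
\end{lemma}

\begin{proof}
Put $q=e^{-u+i\vartheta}$ with $0<u<t$. By \eqref{worm}, the value of $Z$ on $X_2^*A_tX_1$ with the additional insertion $x(q)$ is
\[
\langle\Z_ue^{i\vartheta L_0}\pi(x)e^{-i\vartheta L_0}\Z_{t-u}[X_1],[X_2]\rangle .
\]
It is holomorphic in $q$ by Theorem \ref{HT}. Its Laurent coefficients show that $e^{nu}\Z_ux_n\Z_{t-u}$ does not depend on $u$. Cancelling non-singular factors gives the first formula.

Likewise $[X_s,x(q)]$ is holomorphic on the whole annulus. For $u<s$ its $n$-th Fourier coefficient in $\vartheta$ is $\Z_ux_n\Xi_{s-u}=e^{-nu}x_n\Xi_s$.
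\end{proof}

\begin{proposition}\label{KMS}
The vector $\Xi_s$ is cyclic and separating for $M$. Its modular conjugation is $\J$ and its modular group is $\Ad e^{-4istL_0}$.
\end{proposition}

\begin{proof}
By Prop.~\ref{cardy}$(ii)$, Lemma \ref{RS} and the Reeh--Schlieder theorem, the vectors $[X_s,x(q)]$ are total. So $\Xi_s$ is cyclic for $M$ by Lemma \ref{modes}. As $\J\Xi_s=\Xi_s$, it is also cyclic for $\J M\J\subset M'$.

For $|q|=e^{-s}$ the insertion $x(q)$ lies on the free boundary, and Lemma \ref{diam} gives $\J[X_s,x(q)]=[X_s,x^*(q)]$. Comparing Fourier coefficients, we get
\begin{equation}\label{tomita}
y^*\Xi_s=e^{-2ns}\J y\,\Xi_s
\end{equation}
for $y=x_n$. If \eqref{tomita} holds for $y$ and $y'$, of degrees $n$ and $n'$, then
\[
y'^*y^*\Xi_s=e^{-2ns}\J y\J y'^*\Xi_s=e^{-2(n+n')s}\J yy'\Xi_s .
\]
So it holds for every $y\in M_0$ of degree $n$. Pairing \eqref{tomita} with $\Xi_s$ gives $\langle y\Xi_s,\Xi_s\rangle=0$ for $n\ne0$. Hence the subspaces of $M_0\Xi_s$ of different degrees are orthogonal. Since $M_0\Xi_s$ is a core for the Tomita operator, \eqref{tomita} is its polar decomposition.
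\end{proof}

In particular $M'=\J M\J$. Put $\bar L_0\equiv\J L_0\J$.

For an analytic diffeomorphism $\phi$ of $S^1$, let $X^\phi$ be the end $X$ with the same metric and the parametrization $\gamma\circ\phi^{-1}$. Since $(X_2^\phi)^*X_1^\phi=X_2^*X_1$, the formula $V(\phi)[X]\equiv[X^\phi]$ defines a unitary representation.

\begin{proposition}\label{hamilton}
$V(\phi)=U_\pi(\phi)\J U_\pi(\phi)\J$ and $\Z_t=e^{-t(L_0+\bar L_0-c/12)}$.
\end{proposition}

\begin{proof}
Both sides of the first formula commute with $\J$, and by \eqref{worm} they implement the same inner automorphism of $M$. Their ratio is therefore a homomorphism into the centre of $M$. It is trivial because the group of orientation-preserving analytic diffeomorphisms of $S^1$ is perfect \cite{Her}.

By Lemma \ref{modes}, $\Z_t^{iu}$ and $e^{-itu(L_0+\bar L_0)}$ implement the same automorphisms of $M$ and of $M'$. Hence
\[
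\Z_t=\chi_t\,e^{-t(L_0+\bar L_0-c/12)},
\]
with $\chi_t$ positive, non-singular and affiliated with the centre.

Let $f$ be a M\"obius map that sends $\D$ into its interior. Let $A_f$ be the annulus between $f(S^1)$ and $S^1$, parametrized by $f$ and the identity. The operator
\[
T_f\equiv\frac{\dd(f\D,g)}{\dd(\D,g)}\,\Z(A_f,g)
\]
does not depend on the metric $g$ on $\D$, and $T_{f_1f_2}=T_{f_1}T_{f_2}$. Write $f=\phi_1\circ e^{-t(f)}\circ\phi_2$, with $\phi_1,\phi_2$ automorphisms of $\D$. By \eqref{cyl} and the first formula,
\[
T_f=\chi_{t(f)}\,U_\pi(f)\J U_\pi(f)\J,\qquad U_\pi(f)\equiv U_\pi(\phi_1)e^{-t(f)L_0}U_\pi(\phi_2).
\]
A positive energy representation of the covering of the M\"obius group extends by this formula to the covering of the semigroup of such maps $f$ \cite{Ol}. The central unitaries coming from the covering cancel in $U_\pi(f)\J U_\pi(f)\J$, which is thus multiplicative. It follows that $\chi_{t(f_1f_2)}=\chi_{t(f_1)}\chi_{t(f_2)}$.

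For given $t(f_1)$ and $t(f_2)$, the modulus $t(f_1f_2)$ takes every value $\ge t(f_1)+t(f_2)$, as one sees by moving $f_2\D$ towards $S^1$. So $\chi_t$ is independent of $t$ and equal to its square. Hence $\chi_t=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(d)$]
The modular group in Prop.~\ref{KMS} is inner. By the Pedersen--Takesaki theorem \cite{Ta}, there is a unique normal faithful semifinite trace $\tau$ on $M$ with
\begin{equation}\label{tau}
\langle y\,\Xi_s,\Xi_s\rangle=\tau\big(y\,e^{-4s(L_0-c/24)}\big),\qquad y\in M .
\end{equation}
This identifies $\HH$ with $L^2(M,\tau)$, the involution $\J$ with the adjoint, and $\Xi_s$ with $e^{-2s(L_0-c/24)}$. Prop.~\ref{hamilton} gives the two formulas in $(d)$. Since $\Xi_{s+t}=\Z_t\Xi_s$, it also shows that $\tau$ does not depend on $s$.
\end{proof}

\section{Spectral invariants as amplitudes}\label{inv}

\subsection{The noncommutative area}

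Let $h_0\ge0$ be the bottom of the spectrum of $L_0$ in the representation $\pi$.

\begin{corollary}\label{area}
For every local conformal net and all $t>0$,
\begin{equation}\label{planch}
\Tr_H\big(e^{-2\pi t(L_0-c/24)}\big)=\tau\big(e^{-2\pi(L_0-c/24)/t}\big).
\end{equation}
The limit $a_0=\lim_{t\to0^+}t\log\Tr_H(e^{-2\pi tL_0})$ exists, and
\[
a_0=\frac{\pi}{12}(c-24h_0)=\pi\log\|\Z(A_1)\| .
\]
\end{corollary}

\begin{proof}
The double of $X_s^*X_s$ is a flat torus with sides $4s$ and $2\pi$. Cutting along two straight arcs and rescaling gives $\|\Xi_s\|^2=\Tr_H e^{-(\pi^2/s)(L_0-c/24)}$. Now take $s=\pi/2t$ and $y=1$ in \eqref{tau}. The rest follows from the spectral theorem, since the spectrum of $L_0+\bar L_0$ on $L^2(M,\tau)$ begins at $2h_0$.
\end{proof}

\subsection{Relation to black hole entropy}

Let $c>1$ and write $c=1+6(b+b^{-1})^2$, with $b>0$ or $|b|=1$. For $p>0$, let $H_p$ be the irreducible representation of the Virasoro algebra with lowest weight $h=\frac{c-1}{24}+p^2$.

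\begin{corollary}\label{vir}
For every $c>1$, the theory associated with $\Vir_c$ has
\[
\HH=\int_{p>0}^\oplus H_p\otimes\overline{H_p}\;{\rm d}\nu(p),\qquad
{\rm d}\nu=4\sqrt2\,\sinh(2\pi bp)\sinh(2\pi p/b)\,{\rm d}p ,
\]
and $\tau=\int\Tr_{H_p}{\rm d}\nu(p)$.
\end{corollary}

\begin{proof}
The net $\Vir_c$ is of type I, and its irreducible representations are classified by their lowest weights $h\ge0$ \cite{Cp,LT}. So $\tau=\int\Tr_h{\rm d}\nu(h)$ for some measure $\nu$. Put $\varrho\equiv(c-1)/24$. The character is $q^{h-\varrho}/\eta$ for $h>0$, and $(1-q)q^{-\varrho}/\eta$ for $h=0$, with $\eta$ the Dedekind function. Since $\eta(i/t)=\sqrt t\,\eta(it)$, formula \eqref{planch} reads
\[
\sqrt t\,\big(e^{2\pi t\varrho}-e^{2\pi t(\varrho-1)}\big)=\int e^{-2\pi(h-\varrho)/t}\,{\rm d}\big(\nu-\nu(\{0\})\delta_1\big)(h).
\]
Now use
\[
\sqrt t\,e^{2\pi ta^2}=2\sqrt2\int_0^\infty\cosh(4\pi ap)\,e^{-2\pi p^2/t}\,{\rm d}p
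\]
with $a=(b\pm b^{-1})/2$. By uniqueness of the Laplace transform, $\nu(\{0\})=0$ and $\nu$ is the stated measure.
\end{proof}

This is the spectrum of Liouville theory, and the density is the one found in \cite{ZZ}. The range $1<c\le25$ lies outside the probabilistic construction \cite{GKRV}. For large $h$,
\[
\log\frac{{\rm d}\nu}{{\rm d}p}\sim2\pi\sqrt{\tfrac{c-1}6\big(h-\tfrac{c-1}{24}\big)} .
\]
This is the Cardy formula used in \cite[Sect.~2]{KL}, with $c-1$ in place of $c$. It is one chiral half of the Bekenstein--Hawking entropy of a three-dimensional black hole, cf.~\cite{MV}. Here it is the density of a canonical trace attached to the net.

The example also shows why Theorem \ref{main} is stated for two-sided cobordisms. The amplitude of a disc would be an eigenvector of $\Z_t$. The amplitudes of cylinders with two incoming or two outgoing circles would make $\Z_t$ a compact operator. But for $\Vir_c$ the spectrum of $\Z_t$ is purely continuous.

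\subsection{Discs and the noncommutative Euler characteristic}

We conclude by checking that this obstruction disappears in the rational case.

\begin{corollary}\label{rational}
Let $\A$ be completely rational. Then $\HH=\bigoplus_\rho H_\rho\otimes\overline{H_\rho}$, the sum being over all irreducible sectors. The amplitudes extend to all cobordisms, closed surfaces included, as trace class operators satisfying $(a)$ and $(b)$. The coefficient $a_1$ in \eqref{exp} equals $-\log\Z(S^2)$, with $S^2$ the unit sphere.
\end{corollary}

\begin{proof}
Take $I=S^+$ in the proof of Prop.~\ref{cardy}, and put $E\equiv I\cup\theta I$. The modules associated with $R^+$ and $R^-$ are then conjugate. So $\HH$, as a bimodule over $\A(E)$, is the standard form of $\A(E')'$. By \cite{KLM}, the dual canonical endomorphism of $\A(E)\subset\A(E')'$ is $\bigoplus_\rho\rho\otimes\bar\rho$, and every representation is a direct sum of irreducible ones. By strong additivity, $\pi$ contains every $\rho$. Thus $M=\bigoplus_\rho B(H_\rho)$, a finite sum, and $\Z_t$ is of trace class by \eqref{tau}.

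Let $\tau=\kappa^2\Tr$ on the vacuum summand, with $\kappa>0$. Let $p_0$ be the projection of $\HH$ onto that summand, identified unitarily with the Hilbert--Schmidt operators on $H$. We claim that
\[
p_0[X,O]=\kappa\,\Phi_{\hat X}(O)
\]
for every annular end. For $X=X_s$ and $O=x(q)$ this follows from Lemma \ref{modes} and \eqref{op}, and then for all $O$ by Lemma \ref{RS}. Up to the metric, a general annular end is some $X_s^\phi$. The left side transforms by $\Ad U(\phi)$, by Prop.~\ref{hamilton}. By \eqref{op}, so does the right side, up to a phase. The phase is $1$, because without insertions both sides have positive vacuum expectation.

Put $\delta\equiv\kappa^{-1}\dd(\D,g)\,\Om\otimes\bar\Om$. By \eqref{Phi}, $\langle[X],\delta\rangle$ is the value of $Z$ on $X$ capped with $\D^*$. By Lemma \ref{cut}, as in Prop.~\ref{tensor}, capping a circle of any end amounts to applying $\delta^*$ to the corresponding factor. It follows that the amplitude of a two-sided cobordism is unchanged if we remove an analytically embedded disc and apply $\delta^*$ at the new outgoing circle. By taking adjoints, the same holds for a new incoming circle and $\delta$.

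For an arbitrary cobordism, remove discs until it is two-sided, and contract with $\delta$ and $\delta^*$. Two disjoint choices of discs give the same result, namely the one given by their union. Any two choices are joined by a chain of successively disjoint ones. Properties $(a)$ and $(b)$ are inherited. Splitting off short cylinders at the boundary shows that the amplitudes are of trace class.

Finally $\Z(S^2)=\kappa^{-2}$, and \eqref{planch} gives $a_1=\log\kappa^2$, because all other sectors have positive lowest weight.
\end{proof}

\appendix
\section{Appendix. Conformal nets on discs}\label{nets}

We use the definition of a local conformal net in \cite[App.~A]{KL}. Thus $\A$ is irreducible and diffeomorphism covariant, and we assume it to be non-trivial. It is additive and split \cite{MTW}, and its local algebras are type III factors on a separable space $H$. In every representation $\pi$, diffeomorphisms are implemented by unitaries $U_\pi(\phi)$ in the algebra generated by $\pi$ \cite{DFK,He2}, and the energy is positive \cite{We}.

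Scalar products are linear in the first variable. Let $S^\pm$ be the upper and lower semicircles, and let $\Delta,J$ be the modular objects of $(\A(S^+),\Om)$. By the Bisognano--Wichmann property, $\Delta^{it}$ implements the dilations of $S^+$ and $J$ implements $z\mapsto\bar z$. We put $(\xi,\eta)\equiv\langle\xi,J\eta\rangle$.

A \emph{disc} is a Riemann surface isomorphic to the closed unit disc $\D$, and a \emph{multidisc} is a finite disjoint union of discs. Embeddings are holomorphic and smooth up to the boundary. In coordinate-free form \cite[Sect.~2.2]{HT2}, the net assigns an algebra $\A(K)$ to each oriented interval. It assigns to each disc $D$ a vacuum sector $H(D)$, with a vacuum vector $\Om_D$ and actions of $\A(K)$ for $K\subset\partial D$. Reversing the orientation of $K$ gives an anti-isomorphism $x\mapsto x^t$. Complex conjugation gives an antiunitary $H(D)\to H(\bar D)$ with $\overline{x\xi}=(x^*)^t\bar\xi$. For a multidisc we take tensor products.

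\begin{theorem}[Henriques--Tener \cite{HT1,HT2}]\label{HT}
For each multidisc $B$ embedded in a disc $D$, whose boundary may touch $\partial D$, there is a bounded map $Y:H(B)\to H(D)$ with the following properties.
\begin{itemize}
\item[$(i)$] The maps $Y$ are compatible with composition and with isomorphisms, preserve vacuum vectors, and intertwine $\A(K)$ for $K\subset\partial B\cap\partial D$. They depend holomorphically on the embedding.
\item[$(ii)$] If $B$ is a disc, $Y$ has dense range. After parametrizing the boundaries, it is a non-zero multiple of the operator of the annulus between $\partial B$ and $\partial D$, in the projective $*$-representation of the semigroup of annuli that extends $U$.
\item[$(iii)$] The operator $r^{L_0}$, which corresponds to $r\D\subset\D$, is of trace class for $r<1$.
\end{itemize}
\end{theorem}

These are Theorems A and B and Sect.~2 of \cite{HT2}. The maps $Y$ also commute with complex conjugation, since they are determined by the local algebras and the annulus operators, and $JL_nJ=L_n$.

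For $x\in\A(K)$ with $K\subset\partial B$, the vector $Y(x\Om_B)$ depends only on $x$ and on the oriented interval $K\subset D$ \cite{HT2}. We say that $x$ is \emph{inserted along $K$} from the side of $B$. The vectors $x\Om_B$ are dense in $H(B)$ by the Reeh--Schlieder theorem.

\begin{lemma}\label{diam}
Identify $S^+$ with the diameter $(-1,1)$ by the M\"obius map $m$ that fixes $\pm1$ and sends $i$ to $0$. Let $x\in\A(K)$, with $K$ a compact interval in the open semicircle $S^+$. Inserting $x$ along $m(K)$ from below, or $x^t$ from above, gives the same vector $\Delta^{1/4}x\Om\in H(\D)$.
\end{lemma}

\begin{proof}
Realize $\D$ as the upper half-plane and $S^+$ as $\mathbb R_+$. Put $m_w(z)=e^{-2\pi w}z$, so that $U(m_t)=\Delta^{it}$ for real $t$ and $m=m_{-i/4}$. Let $B$ be a disc in the open first quadrant and let $\xi\in H(B)$. The image $\xi(w)\in H$ of $\xi$ under the embedding $m_w$ is holomorphic near the strip $-\frac14\le{\rm Im}\,w\le0$, and $\xi(w+t)=\Delta^{it}\xi(w)$. Hence $\xi(-i/4)=\Delta^{1/4}\xi(0)$.

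This identity extends to discs $B$ touching $\mathbb R_+$, because $Y$ has dense range and $\Delta^{1/4}$ is closed. Taking $\xi=x\Om_B$ gives the first claim. The second follows by reflection, as $J\Delta^{1/4}x^*\Om=\Delta^{1/4}x\Om$.
\end{proof}

Let a smooth Jordan curve divide a sphere $C$ into discs $P$ and $Q$. There is a unitary $u:H(\bar Q)\to H(P)$, unique up to a phase, that intertwines the boundary algebras. Put $b(\xi,\eta)\equiv\langle\xi,u\bar\eta\rangle$. By Lemma \ref{overlap} below we can normalize this pairing as $b_P\equiv b/b(\Om_P,\Om_Q)$. Then
\begin{equation}\label{transp}
b_P(x\xi,\eta)=b_P(\xi,x^t\eta),\qquad b_{P_1}(Y\xi,\eta)=b_P(\xi,Y\eta)\quad\text{for }P\subset P_1 .
\end{equation}
The second formula holds up to a scalar by Theorem \ref{HT}$(ii)$, because the two annuli are adjoint to each other after conjugation. Evaluating on the vacua shows that the scalar is $1$.

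For a multidisc $B\subset C$ and $O\in H(B)$, choose a disc $P\supset B$ and put
\[
\langle O\rangle_C\equiv b_P(YO,\Om_Q).
\]
Any two choices of $P$ are joined by a chain of inclusions, since $C\smallsetminus B$ is connected.  So $\langle O\rangle_C$ is well defined by \eqref{transp}.

\begin{lemma}\label{split}
If $\xi\in H(P)$ and $O\in H(B)$, with $B$ in the interior of $Q$, then $\langle\xi\otimes O\rangle_C=b_P(\xi,YO)$.
\end{lemma}

\begin{proof}
Enlarging $B$, we may assume that it is one disc whose boundary contains a short circular arc $K$. We may also assume $O=y\Om_B$ with $y\in\A(K)$. Enlarge $P$ to a disc $P_1$ that reaches $K$ from outside $B$, and let $Q_1\supset B$ be the complementary disc. By Lemma \ref{diam}, applied in a small round disc around $K$, we may replace $O$ by the insertion of $y^t$ from the side of $P_1$. Thus, by \eqref{transp},
\[
\langle\xi\otimes O\rangle_C=b_{P_1}(y^tY\xi,\Om_{Q_1})=b_{P_1}(Y\xi,y\Om_{Q_1})=b_P(\xi,YO).\qedhere
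\]
\end{proof}

\section{Appendix. Vacuum overlaps and determinants}

The following lemma combines known formulas.

\begin{lemma}\label{overlap}
With $C=P\cup Q$ as above and any metric on $C$,
\[
|b(\Om_P,\Om_Q)|^2=\frac{\dd(C)}{\dd(P)\,\dd(Q)} .
\]
\end{lemma}

\begin{proof}
The left side is $|\langle U(\phi)\Om,\Om\rangle|^2$, where $\phi$ is the welding diffeomorphism of the curve. We first show, by the welding argument of \cite{FH}, that it is the $c$-th power of a positive number independent of $\A$.

Take a smooth path $\phi_t$ from the identity to $\phi$. With suitable phases, $\frac{\rm d}{{\rm d}t}U(\phi_t)\Om=iT(v_t)U(\phi_t)\Om$, where $T$ is the stress-energy tensor. By a Cauchy integral on the sphere welded with $\phi_t$, write $v_t=v^++v^-$, where $\phi_t^*v^+$ extends holomorphically inside $S^1$ and $v^-$ outside. Then $T(v^-)^*\Om=0$ and $T(\phi_t^*v^+)\Om=0$. By the transformation law of $T$, the vector $U(\phi_t)\Om$ is an eigenvector of $T(v^+)$, and the eigenvalue is $c$ times an integral of the Schwarzian derivative of $\phi_t$. So the overlap solves an equation $f'=c\,a(t)f$, with $a$ independent of $\A$.

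For the $U(1)$-current, which has $c=1$, the left side is $\det(1-GG^*)^{1/2}$, where $G$ is the Grunsky operator of the curve \cite{Se2,TT}. Suppose $\infty$ is interior to $Q$, and let $f,k$ map the interior and exterior of $S^1$ conformally onto $P,Q$, with $k(\infty)=\infty$. Takhtajan and Teo \cite{TT} proved that $\log\det(1-GG^*)=-\mathcal S/12\pi$, where
\[
\mathcal S=\int_{|z|<1}\Big|\frac{f''}{f'}\Big|^2+\int_{|z|>1}\Big|\frac{k''}{k'}\Big|^2+4\pi\log\Big|\frac{f'(0)}{k'(\infty)}\Big| .
\]
So the left side is $e^{-c\mathcal S/24\pi}$.

The right side does not depend on the metric. By the Polyakov--Alvarez formula, it is the power $-c/2$ of
\[
\frac{\det{}'\Delta_C}{{\rm vol}(C)\,\det\Delta_P\,\det\Delta_Q},
\]
normalized to be $1$ for a round circle. Here $\Delta_C$, $\Delta_P$, $\Delta_Q$ are the Laplacians, with Dirichlet conditions on the discs. This normalized ratio is $e^{\mathcal S/12\pi}$ \cite{Wa}.
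\end{proof}

As a check on the constants, for $U(\phi)=e^{\epsilon(L_{-n}-L_n)}$ one has $\mathcal S=2\pi(n^3-n)\epsilon^2+\cdots$, and both sides are $1-\frac c{12}(n^3-n)\epsilon^2+\cdots$.

\section{Appendix. Haagerup spaces}\label{Lp}

Let $N$ be a von Neumann algebra with a cyclic and separating vector. We recall some facts from \cite{Tp}. The spaces $L^p(N)$ lie in a common $*$-algebra of measurable operators, satisfy H\"older's inequality, and are stable under polar decomposition. There is a functional $\tr$ on $L^1(N)\simeq N_*$ with $\tr(\xi\eta)=\tr(\eta\xi)$.

The standard Hilbert space is $L^2(N)$, with natural cone $L^2(N)_+$ and $J\xi=\xi^*$. The given vector is $h^{1/2}$, with $h\in L^1(N)_+$ non-singular, and $\Delta^{1/4}xh^{1/2}=h^{1/4}xh^{1/4}$. In particular $(\xi,\eta)=\tr(\xi\eta)$. If $\xi\in L^4(N)$ has right support $1$, then $N\xi$ is dense in $L^4(N)$. Left multiplication by a bounded, strongly convergent net in $N$ converges pointwise on $L^4(N)$.

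\begin{lemma}\label{L4}
Let $\zeta,T\in L^2(N)$ satisfy $\zeta\zeta^*=h^{1/4}Th^{1/4}$. Then $\zeta=h^{1/4}\xi$ for a unique $\xi\in L^4(N)$.
\end{lemma}

\begin{proof}
We have $\tr(Th^{1/4}xh^{1/4})\ge0$ for all $x\in N_+$, so $T\ge0$ by self-duality. The elements $\zeta$ and $\zeta'\equiv h^{1/4}T^{1/2}$ of $L^2(N)$ satisfy $\zeta\zeta^*=\zeta'\zeta'^*$. By polar decomposition, $\zeta=\zeta'v$ for a partial isometry $v\in N$. Take $\xi=T^{1/2}v$. It is unique because $h$ is non-singular.
\end{proof}

\section{Final comments}

For a net that is not completely rational, Theorem \ref{main} gives an amplitude to every connected surface with at least two boundary circles. It says nothing about closed surfaces or surfaces with one circle. For $\Vir_c$ the torus diverges. One expects closed surfaces of genus at least two to have finite partition functions, but we have not proved this. Nor have we identified the amplitude of a pair of pants with the DOZZ structure constants. So the identification with Liouville theory in Cor.~\ref{vir} concerns the state space and the Virasoro action. For the expected relation between those constants and vacuum conformal blocks, see \cite{CER}.

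The theory constructed here is the diagonal one. The others should arise by replacing $\A$ on the free boundary with a non-local extension. This would require a version of Theorem \ref{HT} for such extensions.

\begin{thebibliography}{99}\small

\bibitem{BDH} A. Bartels, C. Douglas, A. Henriques, \emph{Conformal nets II: conformal blocks}, Commun. Math. Phys. {\bf 354} (2017).

\bibitem{BDL} D. Buchholz, C. D'Antoni, R. Longo, \emph{Nuclearity and thermal states in conformal field theory}, Commun. Math. Phys. {\bf 270} (2007).

\bibitem{Ca} J. Cardy, \emph{Boundary conditions, fusion rules and the Verlinde formula}, Nucl. Phys. B {\bf 324} (1989).

\bibitem{Cp} S. Carpi, \emph{On the representation theory of Virasoro nets}, Commun. Math. Phys. {\bf 244} (2004).

\bibitem{CER} S. Collier, L. Eberhardt, V. A. Rodriguez, \emph{Liouville theory on arbitrary surfaces and Virasoro crossing kernels}, arXiv:2612.03690.

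\bibitem{Co} K. Costello, \emph{Topological conformal field theories and Calabi--Yau categories}, Adv. Math. {\bf 210} (2007).

\bibitem{DFK} C. D'Antoni, K. Fredenhagen, S. K\"oster, \emph{Implementation of conformal covariance by diffeomorphism symmetry}, Lett. Math. Phys. {\bf 67} (2004).

\bibitem{FH} C. Fewster, S. Hollands, \emph{Probability distributions for the stress tensor in conformal field theories}, Lett. Math. Phys. {\bf 109} (2019).

\bibitem{FRS} J. Fuchs, I. Runkel, C. Schweigert, \emph{TFT construction of RCFT correlators I}, Nucl. Phys. B {\bf 646} (2002), and its sequels.

\bibitem{Ga} K. Gaw\c{e}dzki, \emph{Lectures on conformal field theory}, in: Quantum Fields and Strings, Vol.~2, Amer. Math. Soc., 1999.

\bibitem{Gu} B. Gui, \emph{Minkowskian open/closed conformal field theory possibly without vacuum: the Cardy case}, arXiv:2606.30928.

\bibitem{GKRV} C. Guillarmou, A. Kupiainen, R. Rhodes, V. Vargas, \emph{Segal's axioms and bootstrap for Liouville theory}, arXiv:2112.14859.

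\bibitem{Ha} A. Hatcher, \emph{On triangulations of surfaces}, Topology Appl. {\bf 40} (1991).

\bibitem{He1} A. Henriques, \emph{Three-tier CFTs from Frobenius algebras}, in: Topology and Field Theories, Contemp. Math. {\bf 613}, 2014.

\bibitem{He2} A. Henriques, \emph{Loop groups and diffeomorphism groups of the circle as colimits}, Commun. Math. Phys. {\bf 366} (2019).

\bibitem{HT1} A. Henriques, J. Tener, \emph{Every conformal net has an associated unitary VOA}, arXiv:2507.20735.

\bibitem{HT2} A. Henriques, J. Tener, \emph{A genus zero functorial CFT associated to the vacuum sector of a conformal net}, arXiv:2608.24437.

\bibitem{Her} M. Herman, \emph{Sur le groupe des diff\'eomorphismes $\mathbb R$-analytiques du tore}, in: Lecture Notes in Math. {\bf 484}, Springer, 1975.

\bibitem{HK} Y.-Z. Huang, L. Kong, \emph{Modular invariance for conformal full field algebras}, Trans. Amer. Math. Soc. {\bf 362} (2010).

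\bibitem{KL} Y. Kawahigashi, R. Longo, \emph{Noncommutative spectral invariants and black hole entropy}, Commun. Math. Phys. {\bf 257} (2005).

\bibitem{KLM} Y. Kawahigashi, R. Longo, M. M\"uger, \emph{Multi-interval subfactors and modularity of representations in conformal field theory}, Commun. Math. Phys. {\bf 219} (2001).

\bibitem{LT} R. Longo, Y. Tanimoto, \emph{Rotational KMS states and type I conformal nets}, arXiv:1608.08903.

\bibitem{MV} L. McGough, H. Verlinde, \emph{Bekenstein--Hawking entropy as topological entanglement entropy}, JHEP {\bf 11} (2013) 208.

\bibitem{MTW} V. Morinelli, Y. Tanimoto, M. Weiner, \emph{Conformal covariance and the split property}, Commun. Math. Phys. {\bf 357} (2018).

\bibitem{MW} L. M\"uller, L. Woike, \emph{Modular functors with singularities from vertex operator algebras beyond rigidity and finiteness}, arXiv:2608.28579.

\bibitem{Ol} G. Olshanskii, \emph{Invariant cones in Lie algebras, Lie semigroups, and the holomorphic discrete series}, Funct. Anal. Appl. {\bf 15} (1981).

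\bibitem{OS} K. Osterwalder, R. Schrader, \emph{Axioms for Euclidean Green's functions}, Commun. Math. Phys. {\bf 31} (1973).

\bibitem{Se} G. Segal, \emph{The definition of conformal field theory}, in: Topology, Geometry and Quantum Field Theory, Cambridge Univ. Press, 2004.

\bibitem{Se2} G. Segal, \emph{Unitary representations of some infinite dimensional groups}, Commun. Math. Phys. {\bf 80} (1981).

\bibitem{Ta} M. Takesaki, \emph{Theory of Operator Algebras II}, Springer, 2003.

\bibitem{TT} L. Takhtajan, L.-P. Teo, \emph{Weil--Petersson metric on the universal Teichm\"uller space}, Mem. Amer. Math. Soc. {\bf 183} (2006).

\bibitem{Te} J. Tener, \emph{Construction of the unitary free fermion Segal CFT}, arXiv:1608.02095.

\bibitem{Tp} M. Terp, \emph{$L^p$ spaces associated with von Neumann algebras}, Copenhagen University, 1981.

\bibitem{Wa} Y. Wang, \emph{Equivalent descriptions of the Loewner energy}, Invent. Math. {\bf 218} (2019).

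\bibitem{We} M. Weiner, \emph{Conformal covariance and positivity of energy in charged sectors}, Commun. Math. Phys. {\bf 265} (2006).

\bibitem{Xu} F. Xu, \emph{Mutual information and the global index for conformal nets}, arXiv:2612.01718.

\bibitem{ZZ} A. Zamolodchikov, Al. Zamolodchikov, \emph{Liouville field theory on a pseudosphere}, hep-th/0101152.

\end{thebibliography}
\end{document}
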